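\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_q}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\tors}{\mathrm{tors}}

\title{The top Milnor $K$-group of a function field over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finitely generated field of transcendence degree $d$ over a finite field. In this paper, we prove that every Tate class in $H^d(\overline F,\Q_\ell(d))$ is a linear combination of symbols. This is the generalized Tate conjecture for function fields in the top weight, in every dimension. It determines $K_d^M(F)\otimes\Z_\ell$ up to a uniquely divisible subgroup. We also obtain, modulo torsion and divisible subgroups, the expected rank formula at $s=0$ for every smooth projective variety over a global function field.
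\end{abstract}

\maketitle

\section{Introduction}
In this paper, we construct elements with prescribed residues in the Milnor $K$-group $K_d^M(F)$, where $F$ is the function field of an arbitrary variety of dimension $d$ over a finite field. This section describes the problem, the earlier work and the method. The results are stated in Section~\ref{sec:statement}. The central one is Theorem~\ref{thm:A}, and its main content lies in the range $d\ge3$.

\subsection{Background and conjectures}
Let $U$ be a smooth variety over $\F_q$, let $p$ be the characteristic, and let $\ell\ne p$ be a prime. We write $\overline U=U\times\Fb$ and $G=\mathrm{Gal}(\Fb/\F_q)$. The generalized Tate conjecture of Beilinson and Jannsen \cite[\S12]{Ja} predicts that
\[
H^i_\cM(U,\Z(j))\otimes\Q_\ell\to H^i(\overline U,\Q_\ell(j))^G
\]
is surjective. The limit over shrinking $U$ is a conjecture about the function field $F$ of $U$; see \cite[Conjecture 4.16]{BS}.

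For $i=j$, the source of the limit map is $K_j^M(F)\otimes\Q_\ell$. The conjecture is then an $\ell$-adic counterpart of the norm residue theorem of Rost and Voevodsky \cite{Vo}. It does not follow from that theorem, because the symbols that represent a class modulo $\ell^n$ may acquire more and more poles as $n$ grows.

Let $d=\dim U$. For $j\ge d$, the target of the limit map is zero unless $i=j=d$. This remaining case is the subject of the present paper. It is known to follow from Parshin's conjecture; see \cite{Ge} and \cite{Ka2}.

\subsection{Known results}
For $d=1$, the statement amounts to the finiteness of the divisor class group of degree zero.

For $d=2$, Kondo and Yasuda \cite{KY1} used Drinfeld modular curves to prove that, for an elliptic curve $E$ over a global function field, the boundary map from $K_2(E)_\Q$ to the $G_1$-groups of the fibers is surjective. This is the conjecture for the complement of a set of fibers in an elliptic surface. It is the motivic input to their computation of $K_1(E)$ and $K_2(E)$ modulo divisible subgroups in \cite{KY3}, where the lack of an analogue in higher genus is singled out as an obstacle. Chida, Kondo and Yamauchi \cite{CKY} treated certain curves of $\mathrm{GL}_2$-type.

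In higher dimensions, there are the elements of \cite{KY2} on Drinfeld modular varieties. There is also Kahn's theorem \cite{Ka1} for varieties of abelian type satisfying the Tate conjecture, whose range is widened by recent work on abelian varieties \cite{Br}, \cite{Li}, \cite{OAI}. These results concern special varieties, whereas the statement for a function field involves all of its divisors. We know of no earlier result that covers a whole function field with $d\ge3$.

\subsection{Constructing symbols}\label{sec:method}
A Tate class in $H^d(\overline U,\Q_\ell(d))$ is determined by its iterated residues, which are numbers. For the complement of a normal crossing divisor, they sit at the points where $d$ components meet and obey the residue theorem on each curve stratum. We must realize such a system of numbers by symbols that have no other iterated residues.

We fix one linear system and let a finite field $\F_Q$ grow. We use symbols formed from hypersurfaces of the system whose common points are all $\F_Q$-rational. There are many more such symbols than places at which they can have a residue, so cancellation is a problem in finite-dimensional linear algebra. We solve it by showing that the adjoint of the residue map is injective. The square of its norm has a diagonal part, computed on curves, and cross terms, computed on surfaces. The Lang--Weil estimate shows that the diagonal part dominates. No modular parametrization and no hypothesis on the variety are needed.

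The passage from a quadratic form on cochains to codimension two links is modeled on Garland's method \cite{Ga}. Totally split hyperplane sections of a curve are used as relations in Diem's index calculus \cite{Di}. Our monodromy lemma is a form of the uniform position principle \cite{Ra}, and we bound eigenvalues by counting common neighbors, as in \cite{CGW}.

\subsection{Statement of results}\label{sec:statement}
For a finitely generated field $F$ of transcendence degree $d$ over $\F_q$, we put
\[
H^i(F,\Z_\ell(j))=\varinjlim_U H^i(U,\Z_\ell(j)),\qquad
H^i(\overline F,\Q_\ell(j))=\varinjlim_U H^i(\overline U,\Q_\ell(j)),
\]
where $U$ runs over the smooth models of $F$. Let $\Kb(F)$ be the quotient of $K_d^M(F)/\tors$ by its maximal divisible subgroup.

\begin{thm}\label{thm:A}
Let $F$ be as above, and let $\ell\neq p$.
\begin{enumerate}
\item The symbol map $K_d^M(F)\otimes\Z_\ell\to H^d(F,\Z_\ell(d))$ is surjective, and its kernel is uniquely divisible.
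\item It induces an isomorphism $\Kb(F)\otimes\Q_\ell\cong H^d(\overline F,\Q_\ell(d))^G$.
\end{enumerate}
\end{thm}

Let $X$ be a separated scheme of finite type over $\F_q$, and let $X_{(a)}$ be its set of points of dimension $a$. The Gersten complex $K^M_\bullet(X)$ has $\bigoplus_{x\in X_{(a)}}K_a^M(\kappa(x))$ in degree $a$. It has a quotient $\Kb_\bullet(X)$ with terms $\bigoplus_{x\in X_{(a)}}\Kb(\kappa(x))$. We write $V_{(1)}$ for the generalized eigenspace of Frobenius on $V$ with eigenvalue $1$.

\begin{thm}\label{thm:B}
For every $a$, there is an isomorphism
\[
H_a(\Kb_\bullet(X))\otimes\Q_\ell\cong H_a(\overline X,\Q_\ell)_{(1)},
\]
where the right-hand side is Borel--Moore homology. In particular, if $X$ is smooth and proper, then $\Kb_\bullet(X)_\Q$ is exact in all positive degrees.
\end{thm}

Now let $k$ be a global field of characteristic $p$, and let $X$ be a smooth projective geometrically connected variety of dimension $m\ge1$ over $k$. Put
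\[
\Kb(X)=\mathrm{Ker}\Bigl[\Kb(k(X))\to\bigoplus_{x\in X^{(1)}}\Kb(\kappa(x))\Bigr].
\]
This is the version modulo torsion and divisible subgroups of $H^0(X,\mathcal K^M_{m+1})$. Let $G_\wp$ be a decomposition group at a place $\wp$ of $k$.

\begin{thm}\label{thm:C}
The rank of $\Kb(X)$ equals $\sum_\wp\dim H^m(X_{k^{\mathrm{sep}}},\Q_\ell)^{G_\wp}$. This is also the order of vanishing at $s=0$ of $L(h^m(X),s)$ with the Euler factors at the places of bad reduction removed.
\end{thm}

For an elliptic curve, the sum is the number of places of split multiplicative reduction, which is the rank found in \cite{KY3}.

\subsection{The kernel and lower weights}
Parshin's conjecture predicts that the kernel in Theorem~\ref{thm:A}(1) is zero. We do not prove this, and we prove nothing in weights $j<d$.

For $d\ge3$, we also do not prove the conjecture for a fixed open set $U$. Our symbols have residues along auxiliary hypersurfaces, and we show only that these are divisible modulo torsion. This is why Theorems~\ref{thm:B} and~\ref{thm:C} are stated for $\Kb$.

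\subsection{Organization}
Section~\ref{sec:flags} treats iterated residues. Section~\ref{sec:count} contains the point counts. In Section~\ref{sec:chains}, we deduce the linear algebra statement at the heart of the paper. Theorem~\ref{thm:A} is proved in Section~\ref{sec:main}, and Theorems~\ref{thm:B} and~\ref{thm:C} in Section~\ref{sec:var}. The Appendix deals with divisibility by $p$.

\section{Residues at flags}\label{sec:flags}
The aim of this section is Lemma~\ref{lem:detect}, which says that Tate classes of top degree are detected by their iterated residues. The arguments are standard.

\subsection{Flags}
Let $L$ be a finitely generated field of transcendence degree $d$ over $\F_q$ or over $\Fb$. A \emph{flag} of $L$ is a surjective valuation $v:L^\times\to\Z^d$, with the lexicographic order. It is a composite of $d$ discrete valuations, and its center on a proper model is a closed point. With suitable sign conventions, the composite of the $d$ tame symbols is
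\[
r_v:K_d^M(L)\to\Z,\qquad r_v\{f_1,\dots,f_d\}=\det(v(f_1),\dots,v(f_d)).
\]

Suppose that the ground field is $\Fb$. Put $H(L)=\varinjlim_U H^d(U,\Q_\ell(d))$, and let $\cl:K_d^M(L)\to H(L)$ be the symbol map. The residue maps of Galois cohomology with coefficients $\Z/\ell^n$ give $r_v:H(L)\to\Q_\ell$, with $r_v\circ\cl=r_v$.

Let $L'/L$ be finite. If a flag $v'$ lies over $v$, then $r_{v'}(\alpha|_{L'})$ is $r_v(\alpha)$ times the index of the value groups. There is a trace $H(L')\to H(L)$, compatible with the norm on Milnor $K$-groups, whose composite with pull-back is multiplication by $[L':L]$.

Fix a descent of $L$ to a finite field. We call $\alpha\in H(L)$ \emph{quasi-invariant} if a power of $\Frob^n-1$ kills it for some $n\geq1$. Symbols are quasi-invariant.

\subsection{Normal crossing divisors}
By an SNC divisor, we mean a reduced divisor whose components are smooth and meet transversally. Let $X$ be a connected smooth projective variety of dimension $d\ge1$ over $\Fb$, and let $Y=Y_1+\dots+Y_s$ be an SNC divisor with irreducible components $Y_i$.

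A \emph{vertex} is a point lying on $d$ components $Y_{i_1},\dots,Y_{i_d}$, where $i_1<\dots<i_d$. Let $y_1,\dots,y_d$ be their local equations. For a function $\gamma$ on the vertices and a flag $v$, we put
\[
\rho_\gamma(v)=\gamma(x)\det(v(y_1),\dots,v(y_d))
\]
if $v$ is centered at a vertex $x$, and $\rho_\gamma(v)=0$ otherwise.

We call $\gamma$ \emph{balanced} if $\sum_{x\in C}(-1)^{a(x)}\gamma(x)=0$ for every irreducible component $C$ of an intersection of $d-1$ of the $Y_i$. Here $x$ runs over the vertices on $C$, and $Y_{i_{a(x)}}$ is the component through $x$ that does not contain $C$.

\begin{lem}\label{lem:snc}
Let $\alpha\in H^d(X\setminus Y,\Q_\ell(d))$. There is a unique function $\gamma_\alpha$ such that $r_v(\alpha)=\rho_{\gamma_\alpha}(v)$ for all flags $v$. It is balanced, and the kernel of $\alpha\mapsto\gamma_\alpha$ has negative weights.
\end{lem}
\begin{proof}
Let $\iota:X\setminus Y\to X$ be the inclusion. By purity, $R^b\iota_*\Q_\ell$ is the sum of the constant sheaves $\Q_\ell(-b)$ on the $b$-fold intersections $Y_J$. The stalk of $R^d\iota_*\Q_\ell(d)$ is generated by $\{y_1,\dots,y_d\}$ at a vertex and is zero elsewhere. The map $r_v$ factors through the stalk at the center of $v$, because the henselization of the valuation ring contains the strict henselization of $X$ at that point. This gives $\gamma_\alpha$.

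The iterated residue of $\alpha$ along a curve stratum $C$ is a class in $H^1(-,\Q_\ell(1))$ of the complement of the vertices in $C$. Its residues add up to zero, so $\gamma_\alpha$ is balanced.

By the Leray spectral sequence, the kernel is an iterated extension of subquotients of the groups $H^a(Y_J,\Q_\ell(a))$ with $a=d-|J|>0$. These have weight $-a$ by \cite{De}.
\end{proof}

\begin{lem}\label{lem:detect}
A quasi-invariant class $\alpha\in H(L)$ is fixed by a power of Frobenius. If $r_v(\alpha)=0$ for all flags $v$, then $\alpha=0$.
\end{lem}
\begin{proof}
The class comes from a quasi-invariant class on some $U$. Pull-back to a finite extension of $L$ is injective. So by de Jong's theorem \cite[Theorem 4.1]{dJ}, we may assume that $U=X\setminus Y$ as above. By Lemma~\ref{lem:snc}, the map $\alpha\mapsto\gamma_\alpha$ is injective on quasi-invariant classes. Frobenius acts on its target with finite order.
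\end{proof}

A unipotent operator of finite order is trivial. Hence, for $F$ as in Section~\ref{sec:statement},
\begin{equation}\label{eq:ss}
H^d(\overline F,\Q_\ell(d))_{(1)}=H^d(\overline F,\Q_\ell(d))^G.
\end{equation}
This space does not change if $\F_q$ is replaced by the field of constants of $F$.

\section{Counting split hypersurface sections}\label{sec:count}
We refer to Section~\ref{sec:method} for the role of this section. Only Lemmas~\ref{lem:count}, \ref{lem:norm} and~\ref{lem:sieve} are used later.

\subsection{Notation}\label{sec:notation}
In this section and the next, $X$ is a connected smooth projective variety of dimension $d\ge2$ over $\Fb$. We fix $\cL=\mathcal O_X(e)$, where $\mathcal O_X(1)$ is very ample and $e\ge5$. Thus every subscheme of length at most $6$ imposes independent conditions on $|\cL|$. Put $N=\dim|\cL|$. Degrees are taken with respect to $\cL$.

We also fix singular members $D_1,\dots,D_s$ of $|\cL|$ whose sum is an SNC divisor, and call them \emph{special}. A sequence $\sigma$ of members, each of them smooth or special, is \emph{good} if their sum is an SNC divisor. We write $X_\sigma$ for their intersection, and $X_\sigma^\circ$ for the set of points of $X_\sigma$ at which every member is smooth. This is the smooth locus of $X_\sigma$.

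Let $I$ be a sequence of $d-j$ distinct special members, where $j\ge1$. Put $W=X_I$. Let $W_\alpha$ be its irreducible components, which are smooth of dimension $j$, and put $n_\alpha=\deg W_\alpha$.

A sequence $\tau$ of smooth members is \emph{$I$-good} if $(\tau,I)$ is good. We then write $W_\tau=X_{(\tau,I)}$ and $W^\circ_\tau=X^\circ_{(\tau,I)}$. If $\tau$ has length $j-1$, then $W_\tau$ is a curve. Its components $W_\alpha\cap X_\tau$ are smooth of degree $n_\alpha$, and they are irreducible because an ample divisor on a connected smooth projective variety of dimension at least two is connected.

Fix a finite field over which $X$, $\cL$, the $D_i$ and the $W_\alpha$ are defined. Let $\F_Q$ be a finite extension of it; ``rational'' means defined over $\F_Q$. Implied constants do not depend on $Q$ or on the chosen members and points.

A rational $I$-good sequence $\sigma$ of length $j$ is \emph{split} if all points of $W_\sigma$ are rational. For a set $T$ of at most two smooth points of $W$, we put
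\[
\pi_T=\prod_\alpha\frac1{(n_\alpha-|T\cap W_\alpha|)!}.
\]

\subsection{Monodromy}
\begin{lem}\label{lem:mono}
Let $C_1,\dots,C_r\subset X$ be distinct smooth irreducible curves, and let $T\subset X$ be a set of at most two points. Let $P$ be the space of members of $|\cL|$ through $T$. The open subset $P^\circ$ of members transversal to every $C_i$ is non-empty. The monodromy group over $P^\circ$ of the sets $(A\cap C_i)\setminus T$ is the full product of their symmetric groups.
\end{lem}
\begin{proof}
A general member through $T$ does not contain the tangent vector of any $C_i$ at a point of $T$. Tangency at a given point outside $T$ imposes two further conditions. A dimension count gives $P^\circ\ne\emptyset$.

Let $Z_i\subset P\times C_i$ be the universal residual divisor $(A\cap C_i)-(T\cap C_i)$. It is a projective bundle over $C_i$, hence smooth. Two distinct points of $C_i\setminus T$ impose independent conditions on $P$, so the variety of triples $(A,y,y')$ with $y\neq y'$ in $(A\cap C_i)\setminus T$ is irreducible. Thus the monodromy is doubly transitive on the $i$-th set.

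Choose $y\in C_i$ outside $T$ and the other curves. Let $A$ be a general member through $T$ that is tangent to $C_i$ at $y$. Subschemes of length at most $6$ impose independent conditions. Hence $A$ meets $C_i$ with multiplicity exactly two at $y$, and all its other intersections with the curves are transversal.

Over the strict henselization of $P$ at $A$, the $Z_{i'}$ with $i'\neq i$ split completely. The scheme $Z_i$ is a disjoint union of sections and one connected regular scheme of degree two. The latter is irreducible, and it is generically \'etale since $P^\circ\neq\emptyset$. So the monodromy group contains a transposition of the $i$-th set that fixes the other sets pointwise. Its conjugates generate the $i$-th symmetric group.
\end{proof}

\subsection{Estimates}
\begin{lem}\label{lem:count}
Let $\tau$ be a rational $I$-good sequence of length at most $j-1$. Let $T\subset W_\tau^\circ(\F_Q)$ have $t\in\{1,2\}$ elements. Consider the rational members $A$ through $T$.
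\begin{enumerate}
\item For all but $O(Q^{N-t-1})$ of them, $A$ is smooth and $(A,\tau)$ is $I$-good.
\item If $\tau$ has length $j-1$, then $(A,\tau)$ is split for $Q^{N-t}(\pi_T+O(Q^{-1/2}))$ of them.
\item Suppose in addition that $\tau_1$ is another rational $I$-good sequence of length $j-1$, that $T\subset W_{\tau_1}$, and that $W_\tau$ and $W_{\tau_1}$ have no common component. Then both $(A,\tau)$ and $(A,\tau_1)$ are split for $Q^{N-t}(\pi_T^2+O(Q^{-1/2}))$ of them.
\end{enumerate}
\end{lem}
\begin{proof}
The members through $T$ embed $X\setminus T$. By Bertini's theorem, a general one is smooth and transversal to all strata of the divisor $(\tau,I)$ away from $T$. The strata through a point of $T$ have positive dimension, so the same holds at $T$. The exceptional members therefore lie in a proper closed subset, which gives (1).

For (2), apply Lemma~\ref{lem:mono} to the components of $W_\tau$. The members $A$ in (1), together with orderings of the residual points on each component, form a geometrically irreducible variety over $\F_Q$ of dimension $N-t$. It has $\pi_T^{-1}$ rational points above each $A$ for which $(A,\tau)$ is split, and none above any other $A$. Now apply the Lang--Weil estimate \cite{LW}. For (3), do the same with the components of $W_\tau\cup W_{\tau_1}$.

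As $\tau$, $\tau_1$ and $T$ vary, all these varieties are fibers of finitely many morphisms of schemes of finite type. Hence the constants are uniform.
\end{proof}

Suppose that $j\ge2$. Let $\tau'$ be a rational $I$-good sequence of length $j-2$, and let $T\subset W^\circ_{\tau'}(\F_Q)$ have $t\in\{1,2\}$ elements. Let $\cA_T$ be the set of rational members $A$ through $T$ such that $(A,\tau')$ is $I$-good. Put $M(A,A')=1$ if $(A,A',\tau')$ is split, and $M(A,A')=0$ otherwise.

\begin{lem}\label{lem:norm}
The symmetric matrix $E=(M(A,A')-\pi_T)_{A,A'\in\cA_T}$ has operator norm $O(Q^{N-t-1/4})$.
\end{lem}
\begin{proof}
We have $|\cA_T|=Q^{N-t}(1+O(Q^{-1}))$. If $(A,A'',\tau')$ is $I$-good, then Lemma~\ref{lem:count}(2) and (3) give
\[
E^2(A,A'')=Q^{N-t}\bigl(\pi_T^2-2\pi_T^2+\pi_T^2+O(Q^{-1/2})\bigr).
\]
For a given $A$, there are only $O(Q^{N-t-1})$ other $A''$ by Lemma~\ref{lem:count}(1), and for these the entry is $O(Q^{N-t})$. So the absolute values in each row of $E^2$ add up to $O(Q^{2(N-t)-1/2})$. This bounds every eigenvalue of $E^2$.
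\end{proof}

\begin{lem}\label{lem:sieve}
Let $x\in X(\F_Q)$. Let $g$ be a real function with sum zero on the set of all rational members of $|\cL|$ through $x$. Then
\[
\sum_{y\in X(\F_Q),\,y\ne x}\Bigl(\sum_{A\ni y}g(A)\Bigr)^2=O(Q^{N-2})\,\|g\|^2.
\]
\end{lem}
\begin{proof}
For $i\le3$, exactly $\nu_i=|\mathbb P^{N-i}(\F_Q)|$ rational members pass through $i$ distinct rational points. Let $e_y$ be the indicator function of the condition $A\ni y$, minus its mean. The left-hand side is $\sum_y\langle g,e_y\rangle^2$. The Gram matrix of the $e_y$ is $\nu_2-\nu_3$ times the identity plus $\nu_3-\nu_2^2/\nu_1$ times the all-ones matrix. Since $\nu_1\nu_3\le\nu_2^2$, its largest eigenvalue is at most $\nu_2$.
\end{proof}

\section{Chains of hypersurface sections}\label{sec:chains}
The aim of this section is to prove Theorem~\ref{thm:chain}. We keep the notation of Section~\ref{sec:notation}.

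\subsection{Main statement}
Let $B_a$ be the $\Q$-vector space generated by symbols $[\sigma]$, where $\sigma$ is a good sequence of length $a$. Let $C_a$ be the one generated by symbols $[x;\sigma]$ with $x\in X_\sigma^\circ(\Fb)$. In both cases the only relations are that the symbols are alternating in $\sigma$.

Write $\sigma_{\hat\imath}$ for $\sigma$ with its $i$-th member omitted. We define
\[
\partial[\sigma]=\sum_i(-1)^{i-1}[\sigma_{\hat\imath}],\qquad
\partial[x;\sigma]=\sum_i(-1)^{i-1}[x;\sigma_{\hat\imath}],
\]
and
\[
\Sigma:B_d\to C_d,\qquad \Sigma[\sigma]=\sum_{x\in X_\sigma}[x;\sigma].
\]

We call $z\in C_{d-1}$ \emph{admissible} if $\partial z=0$ and there is an element $\epsilon(z)\in B_{d-1}$ with the following property. For every good $\tau$ of length $d-1$ and every irreducible component $C$ of $X_\tau$, the coefficients of the $[x;\tau]$ with $x\in C$ in $z$ add up to $\deg C$ times the coefficient of $[\tau]$ in $\epsilon(z)$.

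For $b\in B_d$, the chain $\partial\Sigma b$ is admissible, and
\begin{equation}\label{eq:eps}
\epsilon(\partial\Sigma b)=\partial b.
\end{equation}

\begin{thm}\label{thm:chain}
Every admissible $z\in C_{d-1}$ equals $\partial\Sigma b$ for some $b\in B_d$.
\end{thm}

\subsection{A spanning statement over a large finite field}
Fix $I$, $j$ and $\F_Q$ as in Section~\ref{sec:notation}. Consider $\Q$-valued functions $\psi(x;\tau)$, alternating in $\tau$, where $\tau$ is a rational $I$-good sequence of length $j-1$ and $x\in W_\tau^\circ(\F_Q)$. We extend them by zero to other arguments. Let $V$ be the finite-dimensional space of those $\psi$ that satisfy two conditions.
\begin{enumerate}
\item[(a)] If $j\ge2$, then $\sum_A\psi(x;A,\tau')=0$ for all $x$ and all $\tau'$ of length $j-2$.
\item[(b)] For each $\tau$, the vector with entries $\sum_{x\in W_\alpha}\psi(x;\tau)$ is a multiple of $(n_\alpha)_\alpha$.
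\end{enumerate}
For a split $\sigma$, the coefficients of $\sum_{x\in W_\sigma}\sum_{i=1}^j(-1)^{i-1}[x;\sigma_{\hat\imath},I]$ define an element $\psi_\sigma\in V$.

\begin{prop}\label{prop:span}
If $Q$ is sufficiently large, then the $\psi_\sigma$ span $V$.
\end{prop}
\begin{proof}
Let $\psi\in V$ be orthogonal to every $\psi_\sigma$ for the inner product with $\|\psi\|^2=\sum_{x,\tau}\psi(x;\tau)^2$. We show that $\psi=0$.

For a split $\sigma$, put $u_i(\sigma)=\sum_{x\in W_\sigma}\psi(x;\sigma_{\hat\imath})$. Orthogonality means that $\sum_i(-1)^{i-1}u_i(\sigma)=0$. Multiply this by $u_1(\sigma)$ and sum over all split $\sigma$. Moving the $i$-th member to the second place shows that $\sum u_1u_i=(-1)^i\sum u_1u_2$ for $i\ge2$. Hence
\begin{equation}\label{eq:garland}
\sum_\sigma u_1(\sigma)^2=(j-1)\sum_\sigma u_1(\sigma)u_2(\sigma),
\end{equation}
where the right-hand side is zero if $j=1$.

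\smallskip
\emph{The left-hand side.} Fix $\tau$ and put $f=\psi(\,\cdot\,;\tau)$. Let $f_\alpha$ be the restriction of $f$ to $W_\alpha$, and let $s_\alpha$ be the sum of its values. Put $\pi=\pi_\emptyset$. For distinct points $x\in W_\alpha$ and $y\in W_\beta$, we have
\[
\pi_{\{x\}}=\pi n_\alpha,\qquad \pi_{\{x,y\}}=\pi n_\alpha(n_\beta-\delta_{\alpha\beta}).
\]
Each component of $W_\tau$ has $Q+O(Q^{1/2})$ rational points. In particular, $(\sum|f(x)|)^2=O(Q)\|f\|^2$. Expanding the square and applying Lemma~\ref{lem:count}(2), we find that the sum of $u_1(A,\tau)^2$ over the $A$ with $(A,\tau)$ split is
\[
\pi Q^{N-1}\Bigl\{\sum_\alpha n_\alpha\Bigl(\|f_\alpha\|^2-\frac{s_\alpha^2}Q\Bigr)+\frac1Q\Bigl(\sum_\alpha n_\alpha s_\alpha\Bigr)^2+O(Q^{-1/2})\|f\|^2\Bigr\}.
\]
By the Cauchy--Schwarz inequality, $\|f_\alpha\|^2-s_\alpha^2/Q\ge-O(Q^{-1/2})\|f\|^2$. So for a lower bound, we may replace $n_\alpha$ by $1$ in the first sum. By (b), the $s_\alpha$ have the same sign, so $(\sum n_\alpha s_\alpha)^2\ge\sum s_\alpha^2$. Summing over $\tau$, we obtain
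\begin{equation}\label{eq:lower}
\sum_\sigma u_1(\sigma)^2\ge\pi Q^{N-1}\bigl(1-O(Q^{-1/2})\bigr)\|\psi\|^2.
\end{equation}

\smallskip
\emph{The right-hand side.} Let $j\ge2$, and fix $\tau'$ of length $j-2$. For $x\in W_{\tau'}^\circ(\F_Q)$, put $g_x(A)=\psi(x;A,\tau')$, and put $R=\sum_x\|g_x\|^2$. The sequences $\sigma=(A,A',\tau')$ contribute
\[
\sum_{x,y\in W^\circ_{\tau'}(\F_Q)}\ \sum_{A,A'\in\cA_{\{x,y\}}}M(A,A')\,g_x(A')\,g_y(A)
\]
to $\sum u_1u_2$. In each inner sum, we write $M=\pi_{\{x,y\}}+E$ and use Lemma~\ref{lem:norm}. There are four kinds of terms.

For $x=y$, the constant part vanishes by (a), and the parts involving $E$ add up to $O(Q^{N-5/4})R$.

For $x\ne y$, the part involving $E$ is at most a constant times
\[
Q^{N-9/4}\sum_{A\in\cA_{\{x,y\}}}\bigl(g_x(A)^2+g_y(A)^2\bigr).
\]
For given $x$ and $A$, the point $y$ lies on the curve $W_{(A,\tau')}$, so it has $O(Q)$ possible values. These parts therefore add up to $O(Q^{N-5/4})R$ as well.

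Finally, for $x\neq y$, the constant part is $\pi_{\{x,y\}}\mu(x,y)\mu(y,x)$, where $\mu(x,y)=\sum_{A\ni y}g_x(A)$. By (a) and Lemma~\ref{lem:sieve}, the sum of the absolute values of these parts is at most $\sum_{x\ne y}\mu(x,y)^2=O(Q^{N-2})R$.

Summing over $\tau'$, we obtain
\begin{equation}\label{eq:upper}
\sum_\sigma u_1(\sigma)u_2(\sigma)=O(Q^{N-5/4})\|\psi\|^2.
\end{equation}
For large $Q$, the relations \eqref{eq:garland}, \eqref{eq:lower} and \eqref{eq:upper} force $\psi=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:chain}}
The \emph{type} of a generator $[x;\tau]$ is the set of special members in $\tau$. Let $I$ be a type of largest cardinality that occurs in $z$, ordered in some way, and put $j=d-|I|\ge1$.

Choose $\F_Q$ so large that all points and members occurring in $z$ are rational and Proposition~\ref{prop:span} applies. Let $\psi(x;\tau)$ be the coefficient of $[x;\tau,I]$ in $z$. No type strictly containing $I$ occurs, so $\partial z=0$ gives (a). The second condition of admissibility gives (b). Hence $\psi=\sum m_\sigma\psi_\sigma$ with $m_\sigma\in\Q$.

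The chain
\[
z-\partial\Sigma\Bigl(\sum m_\sigma[\sigma,I]\Bigr)
\]
is again admissible. It has no terms of type $I$, and it differs from $z$ only in types contained in $I$. We treat the finitely many types in order of decreasing cardinality, enlarging $\F_Q$ at each step. In the end we reach zero. \qed

\section{Main results for function fields}\label{sec:main}
The objective of this section is Theorem~\ref{thm:A}. We first prove a converse to the reciprocity laws for iterated residues, which does not involve $\ell$.

\subsection{Symbols with prescribed residues}
\begin{thm}\label{thm:abel}
Let $X$ be a connected smooth projective variety of dimension $d\ge1$ over $\Fb$, with function field $L$. Let $Y$ be an SNC divisor, and let $\gamma$ be a balanced $\Q$-valued function on its vertices. Then there is $\xi\in K_d^M(L)_\Q$ such that $r_v(\xi)=\rho_\gamma(v)$ for every flag $v$ of $L$.
\end{thm}

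For $d=1$, this says that the group of $\Fb$-points of the Jacobian is torsion. Assume that $d\ge2$. Choose $\cL$ as in Section~\ref{sec:notation} such that every $\cL(-Y_i)$ is very ample. Choose general $R_i\in|\cL(-Y_i)|$, so that $Y+\sum R_i$ is an SNC divisor. We take $D_i=Y_i+R_i$ as the special members.

For a generator $[x;\sigma]$ of $C_d$, let $a_1,\dots,a_d$ be local equations at $x$ of the members of $\sigma$. Let $\rho[x;\sigma]$ be the function on flags whose value is $\det(v(a_1),\dots,v(a_d))$ if $v$ is centered at $x$, and zero otherwise. We extend $\rho$ linearly to $C_d$.

We use the following identity for vectors $w_0,\dots,w_d\in\Z^d$:
\begin{multline}\label{eq:det}
\det(w_1-w_0,\dots,w_d-w_0)\\
=\det(w_1,\dots,w_d)-\sum_{i=1}^d(-1)^{i-1}\det(w_0,w_1,\dots,\widehat{w_i},\dots,w_d).
\end{multline}

\begin{lem}\label{lem:local}
If $c\in C_d$ and $\partial c=0$, then $\rho(c)=0$.
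\end{lem}
\begin{proof}
We may assume that $c=\sum m_\sigma[x;\sigma]$ with a single point $x$. For each $\sigma$ that occurs, the equations $a_1,\dots,a_d$ are local coordinates at $x$. Choose a function $a_0$ that vanishes at $x$ and has general differential. Then for each such $\sigma$, we have $a_0=\sum u_ia_i$ with units $u_i$.

Let $v$ be centered at $x$. Two of the values $v(a_0),\dots,v(a_d)$ coincide, so the left-hand side of \eqref{eq:det} vanishes for $w_i=v(a_i)$. Multiply by $m_\sigma$ and sum over $\sigma$. The last sums in \eqref{eq:det} cancel because $\partial c=0$. What remains is $\rho(c)(v)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abel}]
No vertex of $Y$ lies on any $R_i$. Put
\[
c=\sum_x\gamma(x)\,[x;D_{i_1},\dots,D_{i_d}],
\]
so that $\rho(c)=\rho_\gamma$. Since $\gamma$ is balanced, $\partial c$ is admissible and $\epsilon(\partial c)=0$. By Theorem~\ref{thm:chain}, there is $b=\sum m_\sigma[\sigma]$ with $\partial\Sigma b=\partial c$. Then $\partial b=0$ by \eqref{eq:eps}, and $\rho(\Sigma b)=\rho_\gamma$ by Lemma~\ref{lem:local}.

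For each member $A$, choose a section $s_A$ of $\cL$ defining it. Let $s_0$ be any nonzero section, and put
\[
\xi=\sum_{\sigma=(A_1,\dots,A_d)}m_\sigma\{s_{A_1}/s_0,\dots,s_{A_d}/s_0\}.
\]
Let $v$ be a flag with center $x$, and trivialize $\cL$ near $x$. By \eqref{eq:det} and $\partial b=0$, we have
\[
r_v(\xi)=\sum_\sigma m_\sigma\det(v(s_{A_1}),\dots,v(s_{A_d})).
\]
The terms with $x\notin X_\sigma$ vanish. Hence $r_v(\xi)=\rho(\Sigma b)(v)=\rho_\gamma(v)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
The case $d=0$ is clear. We assume that $d\geq1$ and that $\F_q$ is the field of constants of $F$. Put $L=F\otimes\Fb$.

\smallskip
\emph{Rational surjectivity.} Let $\alpha\in H(L)^G$. By de Jong's theorem, there is a finite extension $L'/L$ such that $\alpha|_{L'}$ is defined on the complement of an SNC divisor in a smooth projective model of $L'$. By Lemma~\ref{lem:snc}, its residues are given by a balanced function with values in $\Q_\ell$. Such a function is a $\Q_\ell$-linear combination of balanced functions with values in $\Q$.

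By Theorem~\ref{thm:abel}, there is $\xi\in K_d^M(L')\otimes\Q_\ell$ with the same residue as $\alpha|_{L'}$ at every flag. Lemma~\ref{lem:detect} gives $\cl(\xi)=\alpha|_{L'}$. Taking the norm to $L$, we see that $\alpha$ comes from $K_d^M(F\otimes\F_{q^n})\otimes\Q_\ell$ for some $n$. Since $\alpha$ is invariant, a further norm shows that it comes from $K_d^M(F)\otimes\Q_\ell$.

\smallskip
\emph{Proof of (1).} Put $K=K_d^M(F)\otimes\Z_\ell$ and $H=H^d(F,\Z_\ell(d))$. For smooth $U$ and $i<d$, the weights of $H^i(\overline U,\Q_\ell(d))$ are at most $2i-2d<0$ by \cite{De}. So the Hochschild--Serre spectral sequence gives $H^{d-1}(U,\Q_\ell(d))=0$ and $H\otimes\Q=H(L)^G$. By the previous step, the cokernel of $K\to H$ is torsion.

The group $H/\ell$ embeds in $H^d(F,\Z/\ell(d))$, and the composite map from $K/\ell$ is bijective by \cite{Vo}. Hence $K/\ell\to H/\ell$ is bijective.

Next consider the Bockstein map and the symbol map
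\[
H^{d-1}_\cM(F,\Q_\ell/\Z_\ell(d))\to K_\tors\to H_\tors.
\]
The first map is surjective. The composite factors through the cycle map to $H^{d-1}(F,\Q_\ell/\Z_\ell(d))$, which is bijective by \cite{Vo} and \cite[Theorem 1.1]{GL}. The latter group maps isomorphically onto $H_\tors$, since $H^{d-1}(U,\Q_\ell(d))=0$. Hence $K_\tors\to H_\tors$ is bijective.

It follows that multiplication by $\ell$ is bijective on the kernel and on the cokernel of $K\to H$. The cokernel is torsion, so it is zero.

\smallskip
\emph{Proof of (2).} Let $K^0(F)\subset K_d^M(F)$ be the common kernel of all $r_v$. By Lemma~\ref{lem:detect}, it is the kernel of the map to $H(L)$. The quotient $K_d^M(F)/K^0(F)$ embeds in a product of copies of $\Z$, so it is torsion free and has no nonzero divisible subgroup.

Let $\xi\in K^0(F)$. For each prime $\ell'\ne p$, its image in $H^d(F,\Z_{\ell'}(d))$ is torsion. By \cite{Vo}, a nonzero multiple of $\xi$ is then divisible by all powers of $\ell'$. The same holds for $p$ by Proposition~\ref{prop:p}. Therefore $K^0(F)/\tors$ is divisible, and
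\begin{equation}\label{eq:K0}
\Kb(F)=K_d^M(F)/K^0(F).
\end{equation}

The map $\Kb(F)\otimes\Q_\ell\to H(L)^G$ is thus defined and surjective. A finitely generated subgroup of $\Kb(F)$ is embedded in $\Z^n$ by finitely many of the $r_v$. It remains embedded after tensoring with $\Q_\ell$, so the map is also injective. \qed

\section{Results for varieties}\label{sec:var}
In this section, we deduce Theorems~\ref{thm:B} and~\ref{thm:C} and record what they give in low degrees.

\subsection{Proofs of theorems}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
Consider the niveau spectral sequence \cite{BO}
\[
E^1_{a,b}=\bigoplus_{x\in X_{(a)}}H^{a-b}\bigl(\overline{\kappa(x)},\Q_\ell(a)\bigr)\Rightarrow H_{a+b}(\overline X,\Q_\ell),
\]
with terms defined as in Section~\ref{sec:statement}. They are inductive limits of finite-dimensional Frobenius modules, so we may apply the exact functor $V\mapsto V_{(1)}$.

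The terms with $b<0$ vanish by the affine Lefschetz theorem. Those with $b>0$ have negative weights. By \eqref{eq:ss} and Theorem~\ref{thm:A}(2), the row $b=0$ becomes $\Kb_\bullet(X)\otimes\Q_\ell$. Its differentials agree up to sign with those of the Gersten complex, since the symbol map commutes with residues and norms. This gives the isomorphism.

If $X$ is smooth and proper, then $H_a(\overline X,\Q_\ell)$ is pure of weight $-a$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $C$ be the smooth projective curve with function field $k$, and let $\F_q$ be its field of constants. Let $\iota:V\to C$ be a non-empty affine open subset over which $X$ has a smooth projective model $f:\cX_V\to V$. Put $d=m+1$ and $\cF=R^mf_*\Q_\ell$.

The group $\Kb(X)$ is the union of the groups $H_d(\Kb_\bullet(\cX_V))$ as $V$ shrinks. By Theorem~\ref{thm:B}, the rank of such a group is the dimension of $H^d(\overline{\cX_V},\Q_\ell(d))_{(1)}$. Frobenius acts trivially on this space, since it embeds in the space \eqref{eq:ss} for $F=k(X)$.

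The group $H^0(\overline V,R^df_*\Q_\ell(d))$ has weight $-d$. By the Leray spectral sequence, our space is therefore $H^1(\overline V,\cF(d))_{(1)}$. By Poincar\'e duality, its dual is $H^1_c(\overline V,\cF)_{(1)}$. There is an exact sequence
\[
H^0(\overline C,\iota_*\cF)\to\bigoplus_{\overline\wp\in\overline C\setminus\overline V}(\iota_*\cF)_{\overline\wp}\to H^1_c(\overline V,\cF)\to H^1(\overline C,\iota_*\cF).
\]
Its outer terms are pure of weights $m$ and $m+1$ by \cite[3.2.3]{De}. Hence
\[
H^1_c(\overline V,\cF)_{(1)}\cong\bigoplus_{\wp\notin V}H^m(X_{k^{\mathrm{sep}}},\Q_\ell)^{G_\wp}.
\]
Places of good reduction contribute zero, because $m\geq1$. So the dimension is independent of $V$ and equals the stated sum.

Finally, $H^0_c(\overline V,\cF)=0$, and $H^2_c(\overline V,\cF)$ has weight $m+2$. By the trace formula, this dimension is the order of vanishing at $s=0$ of the $L$-function of $\cF$ on $V$. The Euler factors at places of good reduction have no zero or pole there.
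\end{proof}

\subsection{Low degrees}
\begin{cor}
Let $X$ be smooth and projective over $\F_q$.
\begin{enumerate}
\item For $a\ge1$, every class in $H_a(K^M_\bullet(X))_\Q$ is represented by a cycle in $\bigoplus_{x\in X_{(a)}}K^0(\kappa(x))_\Q$.
\item The group $\CH_0(X,1)$ is torsion. The space $\CH_0(X,2)_\Q$ is generated by the images of the spaces $\CH_0(S,2)_\Q$, where $S$ runs over the smooth projective surfaces mapping to $X$.
\end{enumerate}
\end{cor}
\begin{proof}
Claim (1) follows from Theorem~\ref{thm:B} and \eqref{eq:K0}.

For $a\le2$, the niveau spectral sequence for higher Chow groups identifies $\CH_0(X,a)$ with $H_a(K^M_\bullet(X))$. If $F$ has transcendence degree one, then $K^0(F)$ is the finite group of nonzero constants. This gives the first half of (2).

If $x\in X_{(2)}$, let $S$ be a resolution of the closure of $x$. The tame symbols on $S$ of an element of $K^0(\kappa(x))$ are constants. So a multiple of that element lies in $\CH_0(S,2)$, which gives the second half.
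\end{proof}

For a smooth projective surface $\cX$ over $\F_q$, the space $K_1(\cX)_\Q$ is the sum of $\mathcal O(\cX)^\times_\Q$, $\CH_0(\cX,1)_\Q$ and $\CH^3(\cX,1)_\Q$. The last is a quotient of $\bigoplus_{x\in\cX_{(0)}}\kappa(x)^\times_\Q$, so all three vanish. By the localization sequence, the surjectivity theorem of \cite{KY1} therefore holds for curves of any genus, as expected in \cite{KY3}.

\appendix
\section{Divisibility by $p$}
The aim of this Appendix is to prove the following statement, which was used for Theorem~\ref{thm:A}(2). It is the analogue of Lemma~\ref{lem:detect} for logarithmic de Rham--Witt sheaves.

\begin{prop}\label{prop:p}
Let $F$ have transcendence degree $d$ over $\F_q$, and let $\xi\in K_d^M(F)$ satisfy $r_v(\xi)=0$ for all flags $v$. Then a nonzero multiple of $\xi$ lies in $\bigcap_np^nK_d^M(F)$.
\end{prop}
\begin{proof}
Using the norm, we may replace $F$ by a finite extension. By de Jong's theorem, we may then assume that $\xi$ is a sum of symbols of units on $U=X\setminus Y$. Here $X$ is smooth and projective over a finite field, and $Y$ is an SNC divisor.

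For $Z$ smooth of pure dimension $a$, put $\Omega(Z)=\varprojlim_nH^0(Z,W_n\Omega^a_{Z,\log})$. If $Z$ is projective and $a>0$, then $\varinjlim_nH^0(Z,W_n\Omega^a_{Z,\log})$ is finite by \cite[\S2, Th\'eor\`eme 3]{CSS}. So its Tate module $\Omega(Z)$ is zero.

For a smooth divisor $Z'\subset Z$, the Gersten resolution \cite{GS} gives an exact sequence
\[
0\to\Omega(Z)\to\Omega(Z\setminus Z')\to\Omega(Z').
\]
By induction on $d$ and on the number of components of $Y$, the iterated residues at the vertices therefore embed $\Omega(U)$ in a sum of copies of $\Z_p$.

These residues of $\mathrm{dlog}\,\xi$ are among the $r_v(\xi)$, so $\mathrm{dlog}\,\xi=0$. The map $\mathrm{dlog}$ is injective on $K_d^M(F)/p^n$ by the theorem of Bloch, Kato and Gabber \cite[\S2]{BK}. This proves the claim.
\end{proof}

\end{document}
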